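\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.9in]{geometry}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\Hhat}{\widehat{H}}
\newcommand{\What}{\widehat{W}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\len}{length}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
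\newcommand{\qed}{\hfill\rule{1.2mm}{3mm}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Division subalgebras of quantum and Sklyanin skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, up to isomorphism, the division subalgebras of finite index in the skew fields of $q$-difference operators and of elliptic difference operators. As a consequence, Castelnuovo's rationality theorem holds for the quantum plane and for the Sklyanin plane.
\end{abstract}

\section{Introduction}

\subsection{Castelnuovo's theorem for skew fields}

\subsubsection{Skew fields of difference operators}

Let $k$ be an uncountable algebraically closed field of characteristic $0$. By Castelnuovo's theorem, a subfield of $k(x,y)$ of transcendence degree $2$ over $k$ is isomorphic to $k(x,y)$. We consider the same question for noncommutative planes.

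Let $G$ be $\Gm$ or an elliptic curve over $k$, written additively. Let $\tau\in G(k)$ have infinite order. We put $K=k(G)$, and let $\sigma$ be the automorphism of $K$ given by translation by $\tau$. Set
\[
Q(G,\tau)=\Frac K[v^{\pm1};\sigma],\qquad vf=\sigma(f)v .
\]
Thus $Q(\Gm,q)=k_q(x,y)$ is the skew field of the quantum plane $yx=qxy$. For an elliptic curve $G$, let $\Sk(G,\tau)$ be the fixed skew field of the involution $f(g)\mapsto f(-g)$, $v\mapsto v^{-1}$. By a result of Van den Bergh, these are the function skew fields of the three-dimensional Sklyanin algebras that are not finite over their centres (see \cite{Artin,SV}). We call them Sklyanin skew fields.

\subsubsection{Subalgebras of finite index}

\begin{thm}\label{thm;main}
Let $E\subset Q(G,\tau)$ be a division $k$-subalgebra of finite left or right index.
\begin{itemize}
\item If $G=\Gm$ and $\tau=q$, then $E\simeq k_{q^e}(x,y)$ for some integer $e\neq0$.
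\item If $G$ is an elliptic curve, then $E\simeq Q(G_1,\tau_1)$ or $E\simeq\Sk(G_1,\tau_1)$, for an elliptic curve $G_1$ and a point $\tau_1$ of infinite order.
\end{itemize}
\end{thm}

\begin{cor}\label{cor;main}
Every noncommutative division $k$-subalgebra of $k_q(x,y)$ is isomorphic to some $k_{q^e}(x,y)$. Every noncommutative division $k$-subalgebra of a Sklyanin skew field is a Sklyanin skew field. In particular, this applies to the fixed skew field of any finite group of $k$-automorphisms.
\end{cor}

Artin \cite{Artin} proposed a list of all skew fields of transcendence degree $2$; see also \cite{SV}. His conjecture predicts that the list is closed under passing to subalgebras of finite index, which is the noncommutative form of Castelnuovo's theorem. Fixed skew fields of $k_q(x,y)$ were computed by Alev and Dumas \cite{AD} for finite groups acting on the quantum plane itself, and by Fryer \cite{Fryer} for finite groups of monomial automorphisms. Bell \cite{Bell} showed that the subalgebras in Corollary \ref{cor;main} have finite index. Rains \cite{Rains2} developed the birational geometry of noncommutative rational and ruled surfaces. That theory starts from a surface, whereas $E$ does not come with a model, or even with a subalgebra of quadratic growth. To our knowledge, arbitrary subalgebras had not been determined in either case of Corollary \ref{cor;main}.

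\begin{rem}
The remaining noncommutative plane, up to birational equivalence, is that of the Weyl algebra. It corresponds to the additive group, and we do not treat it here.
\end{rem}

\subsection{Outline for Theorem \ref{thm;main}}

\subsubsection{Reduction}

We specialize so that $\tau$ acquires large prime order $\ell$. The skew fields become finite over their centres, and the centres are function fields of Poisson surfaces. This way of producing classical limits goes back to Tsuchimoto \cite{Ts} and to Belov-Kanel and Kontsevich \cite{BK,Ko}. Tikaradze \cite{Ti} used it for the noncommutative Noether problem. The geometry of Poisson surfaces, as in \cite{Rains1}, shows that the reduction of $E$ has the desired form. The difficulty is that the generators obtained in this way may have degrees growing with $\ell$, so they need not come from $E$.

\subsubsection{Boundedness}

We choose lattices in the reduction of $E$ whose fibres are stable representations of a quiver, in the sense of King \cite{King}, by the method of Langton \cite{Langton}. We then show that the modules attached to two general fibres of a ruling do not meet (Theorem \ref{thm;torsion}). This step plays stability against two-dimensional duality, an idea familiar from the work of Bridgeland, King and Reid \cite{BKR}. Back in characteristic $0$, it forces these modules to depend on only one parameter, and that gives the generators of $E$.

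\section{Reduction modulo large primes}

\subsection{Setting}

\subsubsection{Choice of the primes}

Put $Q=Q(G,\tau)$. It has an anti-automorphism fixing $K$ and inverting $v$, so we may assume that $Q$ has a finite right $E$-basis $q_1=1,\ldots,q_n$. Left multiplication gives $\rho:Q\to M_n(E)$. Choose generators $f_i$ of the field $K$. The entries of $\rho(v)$ and the $\rho(f_i)$ generate $E$ as a skew field. Indeed, if they generate $E_0$, then $\sum q_iE_0$ is a left ideal of $Q$.

Choose a finitely generated normal subring $R\subset k$ over which these data are defined, and such that $\tau$ has no zero on $\operatorname{Spec}R$. By Siegel's theorem over finitely generated rings \cite{Lang}, the curve $G\setminus\{0\}$ has finitely many $R$-points. Hence, for all but finitely many primes $\ell$, the section $\ell\tau$ vanishes along some height one prime of $R$. These height one primes are distinct. Let $k_\ell$ be an algebraic closure of the residue field.

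Fix a non-principal ultrafilter on the set of these $\ell$. The symbol $\prod$ over $\ell$ denotes the ultraproduct. The field $\prod k_\ell$ is algebraically closed and contains $R$. An isomorphism as in Theorem \ref{thm;main} over $\prod k_\ell$ is defined over a countable subfield, which embeds into $k$ over $R$. So from now on we assume that $k=\prod k_\ell$.

Any object given by finitely many data over $k$ has a reduction over $k_\ell$, which we mark by the index $\ell$. Assertions on reductions are meant for almost all $\ell$. A number is \emph{bounded} if it has a bound independent of $\ell$. A \emph{fixed} curve is the reduction of a curve over $k$.

\subsubsection{Reduced norms}

The skew field $Q_\ell=Q(G_\ell,\tau)$ has degree $\ell$ over its centre
\[
Z_\ell=k_\ell(G'_\ell)(V),\qquad G'_\ell=G_\ell/\langle\tau\rangle,\qquad V=v^\ell .
\]
The $G'_\ell$ are the reductions of a group $G'$ over $k$ of the same type as $G$. Put $Z=k(G')(V)$. We have $Q\subset\prod Q_\ell$ and $Z\subset\prod Z_\ell$. Let $\omega$ be a non-zero invariant $2$-form on $G'\times\Gm$.

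\begin{lem}\label{lem;norm}
The reduced norm of a square matrix over $Q$ lies in $Z$. For $a\in Q$, the poles of all coefficients of the polynomial $\Nrd(a-\lambda)$ lie on a fixed curve. Every element of $k(G')[V]$ is the reduced norm of an element of $K[v]$.
\end{lem}
\pf
Let $\gd>0$ be a divisor on the completion of $G$, and let $\gd'$ be its image. The matrix of $\sum g_iv^i$ over $k_\ell(G)(V)$ involves only the functions $\sigma^j(g_i)$ in its $j$-th row. Hence $\Nrd$ defines a map
\[
\bigoplus_{0\le i\le e}H^0(\gd)v^i\longrightarrow\bigoplus_{0\le i\le e}H^0(\gd')V^i .
\]
The same estimate holds for matrices. Clearing denominators gives the first two claims. The map is homogeneous of degree $\ell$ and vanishes only at $0$, and its source and target have equal dimension. So it is surjective.
\qed

\subsection{The centre of the reduction}

Let $E_\ell\subset Q_\ell$ be the skew field generated by the reductions of finitely many generators of $E$. It does not depend on the generators. Let $Z'_\ell$ be its centre.

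\begin{lem}\label{lem;index}
We have $[Q_\ell:E_\ell]=n$ and $Q_\ell=E_\ell\otimes_{Z'_\ell}Z_\ell$. The $Z'_\ell$ are the reductions of a subfield $Z'\subset Z$ of index $n$.
\end{lem}
\pf
Let $f\in K$ be non-constant. The matrix $\rho(f-c)$ is invertible for every $c\in\prod k_\ell$. So $\rho$ reduces to a homomorphism $\rho_\ell:k_\ell(G)[v^{\pm1}]\to M_n(E_\ell)$. Over an algebraic closure of $Z_\ell$, it is a representation of dimension $n\ell$. Its $n$ composition factors have central characters $x_1,\ldots,x_n$, which are points of $G'\times\Gm$.

For $h=\Nrd(a)\in k(G')[V]$, we have $h(x_1)\cdots h(x_n)=\Nrd\rho(a)\in Z$. Applying this to $h-c$ for $n+1$ constants $c$, we see that the $x_i$ are algebraic over $Z$. If $h\neq0$, then $\rho(a)$ is invertible, so $h(x_i)\neq0$. Thus $Z$ is algebraic over $k(x_i)$. This persists after reduction, so $\rho_\ell$ extends to $Q_\ell$.

Let $e_1,\ldots,e_n$ be the standard column vectors. The elements $a$ with $\rho_\ell(a)e_1=e_1a$ form a skew field containing $E_\ell$. We also have $\rho_\ell(q_i)e_1=e_i$ and $a=\sum q_i\rho_\ell(a)_{i1}$ for all $a$. Hence the $q_i$ are a right $E_\ell$-basis of $Q_\ell$, and
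\begin{equation}\label{eq;equalizer}
E_\ell=\{a\in Q_\ell\mid\rho_\ell(a)e_1=e_1a\}.
\end{equation}
The algebra $E$ is noncommutative, since $Q$ satisfies no polynomial identity. As $\ell$ is prime, we get $E_\ell Z_\ell=Q_\ell$, and therefore $Q_\ell=E_\ell\otimes_{Z'_\ell}Z_\ell$.

Put $Z'=Z\cap\prod Z'_\ell$. The element $\Nrd\rho(a)$ is the norm of $\Nrd(a)$ from $Z_\ell$ to $Z'_\ell$. So the characteristic polynomial over $Z'_\ell$ of any $h\in k(G')[V]$ has coefficients in $Z'$. Taking for $h$ a primitive element of $Z_\ell/Z'_\ell$ gives the last claim.
\qed

This proof does not use $R$. It applies to any pair $(G,\tau)$ over $k$ for which the reductions of $\tau$ have order $\ell$. The lemma also shows that the centre of $E$ is $k$.

\begin{lem}\label{lem;form}
The form $\omega$ is defined over $Z'$.
\end{lem}
\pf
Let $\cO$ be a discrete valuation ring with residue field $k_\ell$ which dominates the chosen local ring of $R$. Let $\varpi$ be a uniformizer, and let $\hbar$ generate the ideal of the locus $\ell\tau=0$. The construction of $Q$ over $\cO/\varpi\hbar$ gives a flat deformation $\widetilde Q$ of $Q_\ell$, and $\rho_\ell$ lifts to it. The condition in (\ref{eq;equalizer}) defines a subring $\widetilde E\subset\widetilde Q$ which maps onto $E_\ell$. If $\varpi^iw\in\widetilde E$ and $\varpi^i\neq0$, then the residue of $w$ lies in $E_\ell$.

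Elements $z,z'\in Z_\ell$ have lifts which are central modulo $\hbar$. The commutator of such lifts is $\hbar\{z,z'\}$. Because $VfV^{-1}=\sigma^\ell(f)$, this bracket is a non-zero constant multiple of the bracket of $\omega$.

We claim that $z\in Z'_\ell$ has such a lift in $\widetilde E$. Suppose that a lift in $\widetilde E$ differs from a lift central modulo $\hbar$ by $\varpi^iw$, where $\varpi^{i+1}$ divides $\hbar$. Then $[w,\cdot\,]$ preserves $E_\ell$. By the Skolem--Noether theorem, the residue of $w$ lies in $E_\ell+Z_\ell$, so we can increase $i$. This proves the claim. Hence $Z'_\ell$ is closed under the bracket, and so is $Z'$.
\qed

\subsection{The Poisson surface}

For a divisorial valuation $\nu$ of $Z$ or $Z'$, put $a(\nu)=1+\ord_\nu\omega$. Under prolongation, $a(\nu)$ is multiplied by the ramification index.

Let $\nu$ be a divisorial valuation of $Z$. If $G=\Gm$, we make a monomial change of the generators of $Q$ so that the coordinate of $G'$ is a unit for $\nu$. Then one of the following holds.
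\begin{description}
\item[(a)] $\nu$ is the divisor $V=0$ or $V=\infty$. Then $a(\nu)=0$, and the residue of $\omega$ is an invariant form on $G'$.
\item[(b)] $\nu$ is a curve in $G'\times\Gm$ which dominates $G'$. Then $a(\nu)=1$.
\item[(c)] $\nu$ is centred over a closed point of $G'$. Then $a(\nu)>0$.
\end{description}

\begin{prop}\label{prop;surface}
There are a subfield $k(C_0)\subset Z'$, a group $C$ of the same type as $G$, and an extension $k(C)/k(C_0)$ of degree $d\le2$ such that
\[
Z'\otimes_{k(C_0)}k(C)=k(C)(U),\qquad\omega=\eta\wedge dU/U ,
\]
with $\eta$ an invariant form on $C$. If $d=2$, the Galois involution exchanges $U=0$ and $U=\infty$. If $G=\Gm$, we can take $d=1$.
\end{prop}
\pf
Take a smooth projective model $S$ of $Z'$ on which $\operatorname{div}\omega=N-\Delta$ has simple normal crossings. Here $N$ is the zero divisor and $\Delta$ is the polar divisor. By the list above, $\Delta$ is reduced and non-zero. The residue of $\omega$ on a component of $\Delta$ pulls back to an invariant form on $G'$. So it has no zeros, and it is an invariant form on a group of the same type. In particular $N\cap\Delta=\emptyset$.

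Resolve the rational map from $\overline{G'}\times\mathbb P^1$ to $S$. The form $\omega$ vanishes along every curve mapping into $N$, so all such curves are exceptional over $\overline{G'}\times\mathbb P^1$. Therefore the intersection form is negative definite on the components of $N$. If $N\neq0$, then $K_S\cdot N=N^2<0$, and $N$ contains a $(-1)$-curve. We contract it and repeat, until $N=0$.

Now $K_S=-\Delta$. After blowing up a point of $\Delta$ if $S=\mathbb P^2$, there is a ruling $S\to C_0$. Its geometric generic fibre meets $\Delta$ in two points. We take for $k(C)$ the function field of a horizontal component of $\Delta$, and for $U$ a coordinate with its zero and pole at the two points.

Suppose that $G=\Gm$. Then $S$ is rational by Castelnuovo's theorem. Contract it to a Hirzebruch surface. Elementary transformations at points of $\Delta$ off the negative section, followed by one contraction, lead to $\mathbb P^2$ and create no zeros of $\omega$. There $\Delta$ is a nodal cubic, as all $a(\nu)\geq0$ and its components are rational. For the projection from a node, the exceptional curve is a section contained in the polar divisor. So $d=1$.
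\qed

Let $R_0$ be the coordinate ring of the reduction of the generic fibre of $S\setminus\Delta\to C_0$. Thus $R_0\otimes_{k_\ell(C_0)}k_\ell(C)=k_\ell(C)[U^{\pm1}]$. Put
\[
H=E_\ell\otimes_{k_\ell(C_0)}k_\ell(C).
\]
It is a skew field, because $d$ is prime to $\ell$.

\begin{prop}\label{prop;brauer}
The algebra $E_\ell$ has an Azumaya $R_0$-order. There is a group $G_1$ over $k$ of the same type as $G$, with a point $\tau_1$ whose reductions have order $\ell$, such that
\[
H\simeq\Frac F[u^{\pm1};\sigma_1],\qquad F=k_\ell(G_1),\qquad u^\ell=U .
\]
Here $\sigma_1$ is translation by $\tau_1$, and its fixed field is $k_\ell(C)$.
\end{prop}
\pf
Call a Brauer class tame at a discrete valuation if it splits over the strict henselization. A tame class of order $\ell$ has a residue in $H^1(\kappa,\mathbb Z/\ell)$, where $\kappa$ is the residue field. The residue vanishes if and only if the class is unramified. Both properties can be tested after a tamely ramified extension of degree prime to $\ell$.

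The class of $Q_\ell$ is the cyclic class $(\chi_0,V)$, where $\chi_0$ is the covering $G_\ell\to G'_\ell$. It is unramified on $G'\times\Gm$, tame in case (a), and unramified in case (c). All curves of $C\times\Gm$, apart from finitely many fixed ones, correspond to curves of $G'\times\Gm$. The fixed ones have $a(\nu)=1$, and so lead to case (b) or (c). It follows that $E_\ell$ is unramified over $R_0$, and that $H$ is unramified on $C\times\Gm$ and tame at $U=0,\infty$.

Let $\chi$ be the residue of $H$ at $U=0$. Over the separable closure of $k_\ell(C)$ the class of $H$ is unramified on $\mathbb P^1$, hence trivial. By Faddeev's exact sequence and Tsen's theorem \cite{GS}, the class of $H$ is $(\chi,U)$. It is non-trivial, and unramified along the fibres of $C\times\Gm\to C$. So $\chi$ is a connected \'etale covering of $C$ of degree $\ell$, that is, an isogeny $G_{1,\ell}\to C_\ell$. (For $G=\Gm$, note that $\ell$ is invertible in $k_\ell$.)
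\qed

\section{Lattices with stable fibres}

\subsection{Statement}

Fix an Azumaya $R_0$-order $\Lambda_0\subset E_\ell$. Let $A_j\in M_{n_j}(E)$ be finitely many matrices. We always include, as $1\times1$ matrices, a set of generators of $E$, two elements $a,b$ that do not commute, and $[a,b]$. A \emph{system of lattices} $L$ consists of right $\Lambda_0$-lattices
\[
L_0\subset E_\ell,\qquad L_0^{n_j}\subset L'_j\subset L''_j\subset E_\ell^{n_j},\qquad\text{with } A_jL'_j\subset L''_j .
\]
We regard it as a representation of a quiver with vertices $0,j',j''$. There are $n_j$ arrows $0\to j'$, given by the coordinate inclusions, and two arrows $j'\to j''$, given by $1$ and $A_j$.

Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $k_\ell$. For a point $s:R_0\to\Omega$, the fibre $L_s$ is the tensor product of $L$ with the simple $\Lambda_0\otimes_s\Omega$-module. It has dimension $\ell$ at $0$, and $n_j\ell$ at $j'$ and $j''$. We call $s$ generic if it is injective.

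\begin{prop}\label{prop;stable}
The matrices $A_j$ and the systems $L$ can be chosen so that the following hold.
\begin{enumerate}
\item The modules $L''_j/L_0^{n_j}$ have bounded length and are supported on a fixed curve.
\item If $s$ is generic and there is a non-zero morphism between $L_s$ and $L_{s'}$, in either direction, then $s=s'$.
\item There are real numbers $\mu(s)$ with the following property. If $L_s\to L_{s'}$ is a non-zero morphism, then $\mu(s)\le\mu(s')$, and in case of equality it is an isomorphism.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop;stable}}

\subsubsection{Systems of minimal cost}

Fix an integer $c>\max n_j$. For a representation $Y$ of the quiver, put
\[
\vartheta(Y)=\sum_j\bigl(\dim Y_{j'}-n_j\dim Y_0\bigr)+c\sum_j\bigl(\dim Y_{j''}-\dim Y_{j'}\bigr).
\]
We call $Y$ semistable if $\vartheta(Y)=0$ and $\vartheta\ge0$ on its subrepresentations. The semistable representations form an abelian category, whose simple objects are called stable.

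The \emph{cost} of $L$ at a maximal ideal $\gp\subset R_0$ is
\[
\sum_j\len_\gp(L'_j/L_0^{n_j})+c\sum_j\len_\gp(L''_j/L'_j).
\]
We choose $L$ with minimal cost at every $\gp$. The algebra $\Lambda_0/\gp$ is split by Tsen's theorem. Replacing $L$ by the preimage of a subrepresentation $Y$ of the fibre at $\gp$ changes the cost by $\vartheta(Y)$. So all fibres are semistable, since semistability is preserved by field extensions.

We check (1). Let $\nu$ be a prolongation of $\gp$ to $Z_\ell$. After inverting $v$ if necessary, $\nu(V)\ge0$. Let $\cA_\nu\subset Q_\ell$ be the $\cO_\nu$-order generated by $v$ and by the functions on $G$ that are integral at $\nu$. Write each entry $x$ of the $A_j$ as $r^{-1}r'$, with $r,r'\in K[v]$ reducing into $\cA_\nu$. Outside a fixed curve one choice works for all $\gp$, with $\nu(\Nrd r)=0$. For each component of that curve we make a separate choice over $k$. Then $\nu(\Nrd r)$ is bounded.

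Put $M=\cA_\nu\Lambda_0$ and $L_0=M\cap E_\ell$. The module $L_0/(L_0\cap x^{-1}L_0)$ embeds into $r^{-1}M/M$. The $\Lambda_0$-length of the latter is at most $n\,\nu(\Nrd r)$. So there is a system whose cost is bounded, and is zero outside a fixed curve. This proves (1).

We check (2). For generic $s$, all arrows of $L_s$ are injective. A subrepresentation $Y$ with $\vartheta(Y)=0$ has $Y_{j'}=Y_{j''}=Y_0^{n_j}$, and $Y_0$ is stable under the generators of $E_\ell$. Hence $L_s$ is stable, and a non-zero morphism as in (2) is an isomorphism. Consider the elements of $E_\ell$ that preserve $L_0$ at $s'$ and commute with this isomorphism. They form a skew field which contains the generators. So it contains $R_0$, and $s=s'$.

\subsubsection{Indivisibility}

For a semistable $Y$, let $[Y]$ be the sum of its stable factors. We take it in the free abelian group on the $\operatorname{Aut}(\Omega/k_\ell)$-orbits of stable representations.

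\begin{lem}\label{lem;primitive}
The $A_j$ can be chosen so that, for a system of minimal cost, no $[L_s]$ is divisible by an integer greater than $1$.
\end{lem}
\pf
Suppose that $[L_s]$ is divisible, and let $\gp$ be the kernel of $s$. Since $\ell$ is prime, $[L_s]=\ell[Y]$ for a semistable $Y$ with dimensions $1,n_j,n_j$. We test semistability on subrepresentations supported at $j',j''$. Because $c>n_j$, we find that the pencil $A_j-\lambda$ on $Y$ has non-zero determinant.

The stable factors of $L_s$ are conjugate to those of $Y$. So the determinant of $A_j-\lambda$ on $L_s$ is non-zero, and has at most $n_j$ distinct roots in $k_\ell$. This determinant is the reduction of $\Nrd(A_j-\lambda)$ multiplied by a power of a uniformizer of $\gp$. We conclude:
\begin{quote}
$(*)$ For each $j$, there are at most $n_j$ values $\lambda\in k_\ell$ at which $\ord_\gp\Nrd(A_j-\lambda)$ exceeds its generic value.
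\end{quote}

Next we show that $\gp$ belongs to a finite set of fixed curves, which depends only on $a$ and $b$. Let $A_j$ be one of $a$, $b$, $[a,b]$. The arrow $0\to j'$ is non-zero on $Y$, since otherwise omitting $j',j''$ gives a subrepresentation with $\vartheta=-1$. Thus $L'_j=L_0$ at $\gp$. Suppose that the three polynomials $\Nrd(A_j-\lambda)$ are integral at $\gp$. Their leading coefficients are units, so also $L''_j=L_0$ at $\gp$. Then $a$ and $b$ act on the fibre of $L_0$ and preserve a complete flag in it. Hence $\Nrd[a,b]$ vanishes at $\gp$. With Lemma \ref{lem;norm}, this proves the assertion.

It remains to add, for each of these fixed curves $\gp$, a matrix that violates $(*)$. Let $\nu$ be a prolongation of $\gp$ to $Z$. It suffices to find $x\in Q$, integral at $\nu$, such that $\nu(\Nrd(x-\lambda))>0$ for $n+1$ values $\lambda\in k$. Indeed, $\Nrd(\rho(x)-\lambda)$ is the norm of $\Nrd(x-\lambda)$, and at the other prolongations special values are at least the generic ones. So we can add $\rho(x)$.

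As $a(\nu)>0$, we are in case (b) or (c). In case (c), take a non-constant $x\in K$ which is regular at the $\ell$ points over the centre of $\nu$. It has bounded degree, so it takes more than $n$ values there.

In case (b), Lemma \ref{lem;norm} gives $r\in K[v]\setminus\{0\}$ whose reduced norm vanishes along $\nu$. Some composition factor $T$ of the left module $K[v^{\pm1}]/K[v^{\pm1}]r$ has $\nu$ in the support of its reduction. It is infinite dimensional over $k$, with $\End T=k$. By the density theorem, some $x\in K[v^{\pm1}]$ has $n+1$ distinct eigenvalues $\lambda$ on $T$. For each of them, $T$ is a quotient of $K[v^{\pm1}]/K[v^{\pm1}](x-\lambda)$. Hence $\Nrd(x-\lambda)$ vanishes along $\nu$.
\qed

\subsubsection{Langton's modifications}

For a given $\ell$, the fibre fails to be stable at only finitely many $\gp$. Give the orbits of their stable factors real weights which are linearly independent over $\mathbb Q$. Give all other orbits weight $0$. For a non-zero semistable $Y$, let $\mu(Y)$ be the weight of $[Y]$ divided by $\dim Y$.

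Suppose that the fibre at $\gp$ has a semistable subobject of larger slope $\mu$. The maximal destabilizing subobject is defined over the residue field. We replace $L$ by its preimage. This changes neither the cost nor the class $[L_s]$. The process stops, by the argument of \cite{Langton}. Otherwise the destabilizing subobjects eventually map isomorphically to one another, and they converge to a proper non-zero subrepresentation with $\vartheta=0$ over the completion at $\gp$. This contradicts the stability of the generic fibre.

At the end no subobject of $L_s$ has slope larger than $\mu(s):=\mu(L_s)$. A subobject of equal slope has class proportional to $[L_s]$. By Lemma \ref{lem;primitive}, it is $0$ or $L_s$. Applying this to the kernel and the image of a morphism gives (3).
\qed

\subsection{Big lattices and deep lattices}\label{subsection;big}

We replace $\Lambda_0$ by the left order of $L_0$, and multiply all lattices on the right by $L_0^{-1}$. Thus $L_0=\Lambda_0$. We extend scalars to $k_\ell(C)$, and put $\Lambda=\Lambda_0\otimes k_\ell(C)\subset H$. The ring $F[u^{\pm1};\sigma_1]$ is a principal ideal domain, so all maximal orders of $H$ are conjugate to it. We choose the isomorphism of Proposition \ref{prop;brauer} so that
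\[
\Lambda=F[u^{\pm1};\sigma_1].
\]
From now on, lattices are right $\Lambda$-lattices.

Put $\FF=\prod F$ and $K_1=k(G_1)$. An element of $\FF$ lies in $K_1$ if and only if it has bounded degree. In particular, $K_1$ is algebraically closed in $\FF$. Let
\[
D=\Frac\FF[u^{\pm1};\sigma_1]\subset\prod H .
\]
A lattice $W\subset H$ is generated by an element of $D$ if and only if $\dim_F(W+\Lambda)/(W\cap\Lambda)$ is bounded.

\begin{lem}\label{lem;symbol}
We have $E\subset D$. If $x\in E$ has degree $0$ in $u$, its leading coefficient lies in $K_1$.
\end{lem}
\pf
By Proposition \ref{prop;stable} (1), each chosen generator $x$ has a right denominator of bounded degree. The orders of $x$ at $u=0,\infty$ equal those of $\Nrd(x)\in Z'$ at $U=0,\infty$, so they are bounded. Hence $x\in D$.

Let $f$ be the leading coefficient of an element $x$ of degree $0$. For general $\lambda\in k$, the degree of $f$ is that of the norm of $f-\lambda$. This norm is the leading coefficient of $\Nrd(x-\lambda)$, which has bounded degree.
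\qed

Let $L^{\oplus}$ stand for any finite direct sum of the lattices $L_0,L'_j,L''_j$. We call a lattice in $H$ \emph{big} if it is the image of some $L^\oplus$ under a row vector over $E$. We call it \emph{deep} if it is the preimage of some $L^\oplus$ under a column vector over $E$. The vectors do not depend on $\ell$.

Both classes contain $\Lambda$ and are stable under $E^\times$. Sums of big lattices are big, and intersections of deep lattices are deep. Each big lattice contains a deep one, and each deep lattice lies in a big one. All of them are generated by elements of $D$.

\section{A vanishing theorem}

\subsection{Statement}

The space $D\otimes_ED$ is a module over the domain $\FF\otimes_k\FF$, through left and right multiplication.

\begin{thm}\label{thm;torsion}
There are $m,m'\in D^\times$ such that $m'\otimes m\in D\otimes_ED$ is a torsion element over $\FF\otimes_k\FF$.
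\end{thm}

\subsection{Duality}

\subsubsection{A resolution}

For a bimodule $M$, let $\DD M$ be $\Ext^2$ from $M$ to the free bimodule of rank one. It is again a bimodule.

The kernel $I$ of $K\otimes_kK\to K$ is a projective $K\otimes_kK$-module. Consider the complex $Q\otimes_KI\otimes_KQ\to Q\otimes_kQ$ and its endomorphism $x\otimes y\mapsto xv\otimes v^{-1}y-x\otimes y$. The cone is a projective bimodule resolution of $Q$ of length $2$. Adding a complement of $Q\otimes_KI\otimes_KQ$ in degrees $1$ and $2$ makes it free. An invariant $1$-form on $G$ gives an isomorphism $\DD Q\simeq Q$. These constructions commute with reduction.

Put $B=\Hom(Q_E,E_E)$, and let $\epsilon:B\to E$ be evaluation at $1$. Tensoring the resolution with $B$ over $Q$, we obtain a resolution
\[
\cK=(\cK_2\to\cK_1\to\cK_0)
\]
of $B$ by free $E$-bimodules of finite rank. Its dual $\cK^\vee$, placed in degrees $2,1,0$, is a resolution of $\DD B\simeq B\otimes_Q\DD Q\simeq B$.

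We shall use the following description of the reductions.
\begin{quote}
$(\dagger)$ For an Azumaya algebra $\cA$ on a smooth surface, $\DD\cA=\cA\otimes\bigwedge^2T$, compatibly with \'etale localization. The isomorphism $\DD Q_\ell\simeq Q_\ell$ is invariant under translations of $G$ and rescalings of $v$. So it is contraction with a constant multiple of $\omega$, which we normalize to be $\omega$. Over an \'etale extension of $Z'_\ell$ splitting $Z_\ell$, the bimodules $Q_\ell$ and $B_\ell$ are sums of $n$ copies of $E_\ell$, with dual bases $e_i$ and $e_i^*$. We have $\epsilon(e_i^*)=1$. By Lemma \ref{lem;form}, the duality isomorphism is the same on all $n$ summands.
\end{quote}

\begin{lem}\label{lem;trace}
There is $t\in B$ which commutes with $E$ and satisfies $\epsilon(t)=1$. Let $\theta$ be the composite
\[
\DD B\simeq B\xrightarrow{\ \epsilon\ }E\xrightarrow{\ 1\mapsto t\ }B .
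\]
Then $\DD\theta=\pm\theta$. Moreover $B\simeq Q$ as $E$-bimodules.
\end{lem}
\pf
Dualize the map $1\otimes\epsilon:Q\otimes_EB\to Q$ of $(Q,E)$-bimodules. We get a map $B\to B\otimes_EQ$ of $(E,Q)$-bimodules. Let $g:B\to Q$ be its composite with $\epsilon\otimes1$. In the notation of $(\dagger)$, the reduction of $g$ sends $e_i^*$ to $ne_i$. So $g\neq0$. It is an isomorphism, because $B$ has right dimension one over $Q$.

Put $t=g^{-1}(1)$. It reduces to $\frac1n\sum e_i^*$. The identities $\epsilon(t)=1$ and $\DD\theta=\pm\theta$ hold after reduction, and $B\to\prod B_\ell$ is injective.
\qed

\subsubsection{Models of the resolution}

Let $e:\DD B\to E$ be the first part of the composite $\theta$. Lift $e$ to $e_0:\cK_0^\vee\to E\otimes_kE$, and lift $1\mapsto t$ to $t_0:E\otimes_kE\to\cK_0$. Extend $t_0e_0$ to a chain map $\theta:\cK^\vee\to\cK$. Fix a homotopy between $\theta^\vee$ and $\pm\theta$.

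We reduce all these data and extend scalars to $H$ on both sides. A map of free bimodules is then a matrix of operators $\lambda\otimes w\mapsto\sum\lambda x_i\otimes y_iw$ on $H\otimes H$, with $x_i,y_i\in E$. Here and below, unmarked tensor products of reductions are over $k_\ell$.

For a lattice $W\subset H$, put $W^*=\{\lambda\in H\mid\lambda W\subset\Lambda\}$. A \emph{model} is a subcomplex $\cK^+\subset H\otimes_E\cK\otimes_EH$ whose terms are direct sums of bimodules $W'^*\otimes W$, with $W$ big and $W'$ deep. By \S\ref{subsection;big}, there are models containing any prescribed bimodules of this kind.

Let $\cK^-\subset H\otimes_E\cK^\vee\otimes_EH$ be the dual of $\cK^+$ as a complex of $\Lambda$-bimodules. Its terms are sums of bimodules $W^*\otimes W'$. We only use models so large that $\theta$ and the homotopy map $\cK^-$ into $\cK^+$, and that $e_0(\cK_0^-)\subset\Lambda\otimes\Lambda$.

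The next lemma is where we use that $\omega$ has no zeros on $C\times\Gm$.

\begin{lem}\label{lem;xi}
There are a finite set $\Sigma\subset E$, deep lattices $W'_0,W'_1$ and big lattices $W_1,W_2$ with
\[
W'_0\subset W'_1\subset W_1\subset W_2,\qquad\Sigma W'_0\subset W'_1,\qquad\Sigma W_1\subset W_2,
\]
and an element $\xi=\sum\lambda_i\otimes w_i\in W_0'^*\otimes W_2$ such that the following hold.
\begin{itemize}
\item $\sum\lambda_iw_i=1$.
\item For $f\in k_\ell(C)$, the element $f\xi-\xi f$ is a sum of elements $\lambda x\otimes w-\lambda\otimes xw$ with $\lambda\in W_1'^*$, $w\in W_1$ and $x\in\Sigma$.
\end{itemize}
\end{lem}
\pf
Take a model. The map $e$ gives $H_0(\cK^-)\to\Lambda$. Extend it to a chain map from $\cK^-$ to a projective bimodule resolution of $\Lambda$, and dualize. We obtain a bimodule map $\DD\Lambda\to H_0(\cK^+)$. By $(\dagger)$, its composite with $\epsilon:H_0(\cK^+)\to H$ is contraction with $\pm n\omega$. The image of this composite is $\Lambda$, by Proposition \ref{prop;surface}. So $H_0(\cK^+)$ has an element which commutes with $\Lambda$ and is mapped to $1$ by $\epsilon$.

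Let $\Sigma$ generate $E$. The bimodule $E$ is the quotient of $E\otimes_kE$ by the relations $x\otimes1-1\otimes x$ for $x\in\Sigma$. Lift $\epsilon$ to a map from $\cK_1\to\cK_0$ to this presentation. Choose the four lattices so that they accommodate the images of $\cK_1^+$ and $\cK_0^+$. The image of our element is the required $\xi$.
\qed

\subsection{Almost linear operators}

In this subsection a point is a homomorphism $s:F[U^{\pm1}]\to\Omega$. Put $z=U-s(U)$. For a lattice $W$, put $\What_s=W\otimes_{F[U^{\pm1}]}\Omega[\![z]\!]$, and put $\Hhat_s=\widehat\Lambda_s[z^{-1}]$. The fibre $\widehat L_s/z\widehat L_s$ is the representation $L_s$ of Proposition \ref{prop;stable}. For a second point $s'$ we write $z'$. We call $s,s'$ \emph{independent} if $s(F)$ and $s'(F)$ are algebraically independent over $k_\ell$.

Let $\pr:\Lambda\to F[U^{\pm1}]$ be the projection that kills $Fu^i$ for $\ell\nmid i$. It gives a perfect pairing of $W^*$ and $W$ over $F[U^{\pm1}]$. Consider $F\otimes F$-linear maps $W'^*\otimes W\to\Omega$, where the left factor $F$ acts through $s'$ and the right one through $s$. Those killed by powers of $z$ and $z'$ correspond to continuous linear maps $\varphi:\What_s\to\Hhat_{s'}/\What'_{s'}$, by the formula
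\begin{equation}\label{eq;functional}
\lambda\otimes w\longmapsto\res_{z'}\pr\bigl(\lambda\varphi(w)\bigr).
\end{equation}

A \emph{test} consists of a finite subset of $E$, a big lattice $W$ and a deep lattice $W'$. A continuous $\Omega$-linear operator $\varphi:\Hhat_s\to\Hhat_{s'}$ \emph{passes} the test if $[\varphi,x]\What_s\subset\What'_{s'}$ for all $x$ in the subset. For any lattice $Y$, we write $\varphi_Y$ for the map induced by $\varphi$ from $\widehat Y_s$ to $\widehat Y_{s'}[z'^{-1}]/\widehat Y_{s'}$.

\begin{lem}\label{lem;operators}
There is a test with the following property. Let $s,s'$ be independent, and let $\varphi:\Hhat_s\to\Hhat_{s'}$ and $\varphi':\Hhat_{s'}\to\Hhat_s$ pass the test. Then $\varphi_\Lambda=0$ or $\varphi'_\Lambda=0$.
\end{lem}
\pf
We use the data of Lemma \ref{lem;xi}. The test contains $\Sigma$, the entries of the $A_j$, and the entries of the vectors defining the $W_i$ and $W'_i$. We take its lattices so big and so deep that $[\varphi,x]W_2\subset W'_0$ for $x\in\Sigma$, and that the maps $\varphi_Y$ commute with the arrows of $L$ and with the defining vectors. Suppose that $\varphi_\Lambda\neq0$ and $\varphi'_\Lambda\neq0$.

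\medskip\noindent{\it Step 1: isomorphisms of fibres.}
Multiply $\varphi$ by powers of $z$ and $z'$ so that the morphism $\varphi_L$ is non-zero and is killed by $z$ and $z'$. The test is still passed. Now $\psi=z'\varphi$ induces a non-zero morphism $L_s\to L_{s'}$. In the same way, $\psi'=z\varphi'$ induces one in the other direction. By Proposition \ref{prop;stable}, the points are not generic, and both morphisms are isomorphisms. The endomorphisms of $L_s$ are scalars, so we may assume that the two are inverse to each other.

Let $Y$ be one of the four lattices of Lemma \ref{lem;xi}. It is a quotient or a saturated submodule of some $L^\oplus$. Hence $\varphi_Y$ and $\varphi'_Y$ are killed by $z$ and $z'$, and $\psi'\psi$ is the identity on $\widehat Y_s/z\widehat Y_s$.

The points $s,s'$ take values in finite extensions $F_1,F_2$ of $F$. The test is a linear condition with coefficients in $\Frac(F_1\otimes F_2)$. So we could have chosen $\varphi,\varphi'$ defined over this field, and we assume that we did.

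\medskip\noindent{\it Step 2: factorization through a constant diagram.}
Consider the diagrams of finite dimensional $F_1$-vector spaces at $s$
\[
\cA=\bigl(\What_i/z\What'_j\bigr),\qquad\cB=\bigl(\What_i/\What'_j\bigr),\qquad i\in\{1,2\},\ j\in\{0,1\}.
\]
Their arrows are the natural maps, and the maps from $(1,0)$ to $(2,1)$ given by the elements of $\Sigma$. Let $p:\cA\to\cB$ be the projection and $i:\cB\to\cA$ multiplication by $z$. Thus $pi=z$ is nilpotent.

The operators $\psi$ and $\psi'$ induce morphisms between these diagrams and the corresponding diagrams at $s'$. By Step 1, $\psi'\psi-1$ kills $\What'_j/z\What'_j$ and has image in $z\What_i/z\What'_j$. So there is an endomorphism $h$ of $\cB$ such that
\[
\psi'\psi=1+ihp\ \text{ on }\cA,\qquad\psi'\psi=1+zh\ \text{ on }\cB .
\]
The diagrams at $s'$ are defined over $F_2$. We specialize $F_2$ at a general $k_\ell$-point. This makes all the morphisms defined over $F_1$, and the diagrams at $s'$ defined over $k_\ell$.

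Call a morphism constant if it factors through a diagram defined over $k_\ell$. These morphisms form a two-sided ideal. In the quotient of $\End\cB$ by this ideal, $zh=-1$ with $z$ nilpotent. So the quotient is zero, and $1_\cB$ is constant. Then $ihp$ is constant, and so is $1_\cA=\psi'\psi-ihp$. Write $1_\cA=\beta\alpha$, where $\alpha:\cA\to Y\otimes F_1$ and $\beta:Y\otimes F_1\to\cA$ for a diagram $Y$ over $k_\ell$.

\medskip\noindent{\it Step 3: contradiction.}
Let $y_r$ be a basis of the term $(2,0)$ of $Y$, and write $\alpha(w)=\sum y_r\alpha_r(w)$. Define an $F\otimes F$-linear map
\[
\Phi:W_0'^*\otimes W_2\longrightarrow F_1\otimes F_1,\qquad
\Phi(\lambda\otimes w)=\sum_r\res_z\bigl(z^{-1}\pr(\lambda\,\beta(y_r))\bigr)\otimes\alpha_r(w).
\]
The arrows of $Y$ have coefficients in $k_\ell$. Therefore $\Phi$ kills the elements $\lambda x\otimes w-\lambda\otimes xw$ of Lemma \ref{lem;xi}. So $\Phi(\xi)$ is killed by $f\otimes1-1\otimes f$ for every $f\in k_\ell(C)$. As $F_1\otimes F_1$ is a domain, $\Phi(\xi)=0$.

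On the other hand $\beta\alpha=1$. So the multiplication map $F_1\otimes F_1\to F_1$ sends $\Phi(\xi)$ to $\res_z\bigl(z^{-1}\pr(\sum\lambda_iw_i)\bigr)=1$. This is a contradiction.
\qed

\subsection{Proof of Theorem \ref{thm;torsion}}

\subsubsection{The parts of finite length}

Put $\Omega_0=\Frac(F\otimes F)$ and $M^\pm=H_0(\cK^\pm)\otimes_{F\otimes F}\Omega_0$. These are finitely generated modules over the two-dimensional regular ring $\Omega_0[U^{\pm1},U'^{\pm1}]$, where $U$ acts on the right and $U'$ on the left. Let $M_0^\pm\subset M^\pm$ be the maximal submodules of finite length.

After tensoring with $H$ on both sides, the complexes resolve $H\otimes_{E_\ell}B_\ell\otimes_{E_\ell}H$, on which the two actions of $k_\ell(C_0)$ agree. So over $\Omega_0$ their homology is supported on finitely many curves $U=y$ and $U'=y'$. Here $y$ is algebraic over the right copy of $F$, and $y'$ over the left copy.

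\begin{lem}\label{lem;vanishing}
For a sufficiently large model, $\theta(M_0^-)=0$.
\end{lem}
\pf
We work over $\Omega_0$. The homology of $\cK^+$ is torsion, so there is a natural exact sequence
\[
0\to\DD M^+\to M^-\to\Ext^1\bigl(H_1(\cK^+),\Lambda\otimes\Lambda\bigr)\to0 .
\]
The last term has no non-zero submodule of finite length, and $\DD M^+=\DD M_0^+$. Hence $M_0^-=\DD M_0^+$. By the fixed homotopy, $\theta:M_0^-\to M_0^+$ is its own dual up to sign. Duality is exact and faithful on modules of finite length, and it exchanges the two sides. So if this map is non-zero at a pair of points $(s,s')$, it is also non-zero at $(s',s)$. Such points are independent.

Suppose that this happens. By the Artin--Rees lemma, there is a functional on $M^+$, killed by powers of $z$ and $z'$, which does not vanish on $\theta(M_0^-)$. Pull it back by $t_0$, and let $\varphi$ be an operator representing the result as in (\ref{eq;functional}).

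For $x\in E$, the element $t_0(x\otimes1-1\otimes x)$ is a boundary in $\cK$, because $t$ commutes with $x$. Hence $\varphi$ passes any given test once the model is large enough. We have $\theta(\cK_0^-)\subset t_0(\Lambda\otimes\Lambda)$, so $\varphi_\Lambda\neq0$. The pair $(s',s)$ gives $\varphi'$ in the same way. This contradicts Lemma \ref{lem;operators}.
\qed

\subsubsection{Elements of bounded degree}

\begin{lem}\label{lem;expansion}
Let $\kappa\supset k_\ell$ be a field, and let $f\in k_\ell(G)$ be non-constant. Let $Y$ be a finite dimensional $\kappa$-subspace of a vector space over $\Frac(Q_\ell\otimes\kappa)$. If $Y$ has codimension at most $c$ in $Y+fY$ and in $Y+vY$, then $\dim Y\le c^2$.
\end{lem}
\pf
Choose a basis of the vector space, and filter by the degree in $v$. Let $Y_i$ be the graded pieces of $Y$. A non-zero $Y_i$ is not stable under $f$, so at most $c$ of them are non-zero. The $i$-th piece of $Y+vY$ has dimension at least $\max(\dim Y_i,\dim Y_{i-1})$. So the decreases of the sequence $\dim Y_i$ add up to at most $c$, and $\dim Y_i\le c$ for all $i$.
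\qed

Fix a model as in Lemma \ref{lem;vanishing}. Choose $b\in\cK_0^\vee$ whose class is mapped to $1$ by $e$.

\begin{lem}\label{lem;element}
There are $m,m'\in D^\times$ such that $m'bm$ lies in $\cK_0^-$ and its class lies in $M_0^-$.
\end{lem}
\pf
Let $T$ be the sum of the localizations of $M^-$ at the generic points of the curves $U=y$. It is a vector space over $\Frac(H\otimes F)$, with $H$ acting on the left and $F$ on the right. As a right $\Lambda$-module it is killed by a non-zero polynomial in $U$.

Let $b_1=b,\ldots,b_n\in\cK_0^\vee$ lift a right $E$-basis of $\DD B\simeq Q$. For a sufficiently deep $W$, the sets $b_iW$ lie in $H\cK_0^-$. Their images span a finite dimensional $F$-subspace $Y\subset T$. Let $x\in E$. In $\cK_0^\vee$ we have $xb_i=\sum_jb_jx_{ji}$ modulo a boundary, with $x_{ji}\in E$. So there is a deep $W'\subset W$ such that $x$ maps the image of each $b_iW'$ into $Y$. Thus $Y$ has bounded codimension in $Y+xY$.

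Apply this to the entries of $\rho(f)$ and $\rho(v)$. Lemma \ref{lem;expansion}, for the subspace $\bigoplus q_i\otimes Y$ of $Q_\ell\otimes_{E_\ell}T$, shows that $\dim Y$ is bounded. So the kernel of $W\to T$, $w\mapsto bw$, is a lattice of bounded codimension. It is generated by some $m\in D^\times$.

The same argument on the other side gives $m'$ for the curves $U'=y'$. After replacing $m$ and $m'$ by multiples, $m'bm\in\cK_0^-$. Its class vanishes at the generic point of every curve, so it lies in $M_0^-$.
\qed

\subsubsection{Return to characteristic $0$}

By Lemmas \ref{lem;vanishing} and \ref{lem;element}, $\theta(m'bm)$ is a boundary in $\cK^+\otimes\Omega_0$ for almost all $\ell$. All lattices have generators in $D$. So the differential of $\cK^+$ and the vector $\theta(m'bm)$ are reductions of a matrix and a vector over the skew Laurent polynomial ring in $u,u'$ with coefficients in $\Frac(\FF\otimes_k\FF)\subset\prod\Omega_0$.

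Take a Gr\"obner basis of the image of this matrix. Its reduction is a Gr\"obner basis for almost all $\ell$, since Buchberger's criterion consists of finitely many identities. A non-zero normal form has non-zero reduction. Hence the vector is a boundary over $\Frac(\FF\otimes_k\FF)$.

Clearing denominators, we see that $\theta(m'bm)$ is a torsion element of $D\otimes_EB\otimes_ED$. The map $\epsilon$ sends it to $m'\otimes m$. This proves Theorem \ref{thm;torsion}.
\qed

\section{Algebraicity}

\subsection{A simple submodule}

Let $\LL\supset k$ be a field. The ring $Q\otimes_k\LL$ is a localization of $(K\otimes_k\LL)[v^{\pm1};\sigma]$. Here $K\otimes_k\LL$ is a Dedekind domain with no periodic non-zero prime ideal. So $Q\otimes_k\LL$ is a simple hereditary noetherian domain \cite{MR}. Its finitely generated torsion modules have finite length and finite dimensional endomorphism algebras.

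The same holds for $E\otimes_k\LL$. Indeed, $E$ has centre $k$, $Q$ is free over $E$, and $E$ is a bimodule summand of $Q$ by Lemma \ref{lem;trace}. Being simple and infinite dimensional, $E\otimes_k\LL$ has no non-zero module of finite dimension over $\LL$.

We regard $D$ as a module over $E\otimes_k\FF$, with $\FF$ acting on the right.

\begin{lem}\label{lem;simple}
There is a simple torsion submodule $\cN\subset D$ such that $\cN u=\cN$ and $\End\cN=\FF$.
\end{lem}
\pf
Write the relation of Theorem \ref{thm;torsion} as $\sum g'_im'\otimes mg_i=0$, with the $g_i\in\FF$ linearly independent over $k$ and $g'_i\neq0$. Then the $mg_i$ are linearly dependent over $E$. So $m$ is torsion, and $D$ has a simple torsion submodule $X$. Each $Xu^i$ is simple. Their sum $\cN$ is not direct, because $\dim_\FF X>1$ and $D$ has rank one over $\FF[u^{\pm1}]$. It follows that $\cN$ is semisimple of finite length.

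It remains to show that $\End\cN=\FF$. Let $M$ be the dual of $\End\cN$, with the semilinear action of $u$. Evaluation is a map $\cN\to\cN\otimes_\FF M$ which is linear over $E$ and over $\FF[u^{\pm1}]$. By localization it extends to $D\to D\otimes_\FF M$. This extension is determined by the image of $1$, and its $E$-linearity can be checked on generators. So it has a reduction $H\to H\otimes_FM_\ell$.

Thus each $\beta\in\End\cN$ is induced by endomorphisms of $H$ that are left $E_\ell$-linear and right $F$-linear. These are right multiplications by elements of $F(U)$. Since $\beta$ is algebraic over $\FF$, those elements lie in $F$.
\qed

\subsection{The field of definition}

\begin{prop}\label{prop;algebraic}
The module $\cN$ contains a non-zero element which is torsion over $E\otimes_kK_1$.
\end{prop}
\pf
Let $\cN'\subset D$ be the analogue of $\cN$ with left and right exchanged. The torsion elements of $D\otimes_ED$ form a bimodule over $\FF[u^{\pm1}]$, and $D$ has rank one on each side. So we may assume that $m\in\cN$ and $m'\in\cN'$. Thus $\cN'\otimes_E\cN$ has non-zero torsion over $\FF\otimes_k\FF$.

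The modules $\cN$ and $\cN'$ are finitely presented. They come from modules $X$ and $X'$ over a finitely generated subfield $\LL\subset\FF$, of transcendence degree $r$ over $k$. By flat base change, $X'\otimes_EX$ has non-zero torsion over the regular domain $\LL\otimes_k\LL$. Let $\gq\neq0$ be an associated prime.

Take a projective resolution $0\to P_1\to P_0\to X'\to0$. Tensoring it with $X$ over $E$ gives a projective resolution of $X'\otimes_EX$ over $\LL\otimes_k\LL$. Hence $\gq$ has height one, and $\Tor_1(X'\otimes_EX,\kappa)\neq0$ for its residue field $\kappa$.

Let $\LL_1,\LL_2\subset\kappa$ be the left and right copies of $\LL$, and put $X_\kappa=X\otimes_{\LL_2}\kappa$. This $\Tor$ group consists of the $E\otimes_k\LL_1$-linear maps to $X_\kappa$ from the cokernel of $P_0^\vee\to P_1^\vee$, which is a torsion module. We obtain a relation
\begin{equation}\label{eq;relation}
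\sum x_i\,y\,c_i=0,\qquad0\neq y\in X_\kappa,\qquad0\neq\sum x_i\otimes c_i\in E\otimes_k\LL_1 .
\end{equation}

The field $\kappa$ has transcendence degree $r-1$ over $\LL_2$. Choose $g_1,\ldots,g_{r-1}\in\LL_1$ algebraically independent over $\LL_2$. Any two of the $c_i$ are algebraically dependent over $k(g_1,\ldots,g_{r-1})$. Specialize $\kappa$ over $\LL_2$, into an algebraic closure $\overline\FF$, by sending the $g_j$ to general elements of $k$. We get a relation (\ref{eq;relation}) with $y\in\cN\otimes_\FF\overline\FF$, in which the $c_i\in\overline\FF$ generate a field of transcendence degree at most one over $k$.

We may assume that the $c_i$ are non-zero, and that the leading terms of the $x_i$ with respect to $u$ are linearly independent over $k$. Multiplying on the left by an element of $E$, we may also assume that the largest degree of the $x_i$ is $0$. Let $f_i$ be the leading coefficients of those of degree $0$. They lie in $K_1$ by Lemma \ref{lem;symbol}. The leading term of (\ref{eq;relation}) gives $\sum\sigma_1^j(f_i)c_i=0$ for some $j$.

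So $K_1$ and the field generated by the $c_i$ are not linearly disjoint over the algebraically closed field $k$. Therefore all $c_i$ are algebraic over $K_1$, and $y$ is torsion over $E\otimes_kK_1$. The same is true of its coordinates with respect to a basis of $\overline\FF$ over $\FF$.
\qed

\subsection{Proof of Theorem \ref{thm;main}}

By Proposition \ref{prop;algebraic}, $\cN$ contains a simple torsion $E\otimes_kK_1$-module $X_1$. It has finite dimension over $E$. By Tsen's theorem, $\End X_1$ is a finite field extension of $K_1$. As $K_1$ is algebraically closed in $\FF$, the module $X_1\otimes_{K_1}\FF$ is simple. So it maps isomorphically onto $\cN$, and $\End X_1=K_1$.

It follows that the simple $E\otimes_kK_1$-submodules of $\cN$ are the $X_1c$ with $c\in\FF^\times$. In particular, $X_1$ is stable under $u_1=uc$ for a suitable $c$. Non-zero elements of $K_1[u_1]$ act injectively, hence bijectively, on the finite dimensional $E$-space $X_1$. So $X_1$ is a right vector space over
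\[
Q_1=\Frac K_1[u_1^{\pm1};\sigma_1]\simeq Q(G_1,\tau_1).
\]
Its dimension is one, because $\cN$ has rank one over $\FF[u_1^{\pm1}]$.

Write $X_1=yQ_1$. Then $y^{-1}Ey\subset Q_1$ has finite left index. The reduction of $Q_1$ is $H$, and that of $y^{-1}Ey$ is $y^{-1}E_\ell y$. Lemma \ref{lem;index}, applied to $Q_1$ with the sides exchanged, gives
\[
\dim_EX_1=[H:E_\ell]=d .
\]

Suppose that $d=1$. Then $E\simeq Q(G_1,\tau_1)$. This includes the case $G=\Gm$. In that case $\tau_1$ is a multiplicative commutator in $k_q(x,y)$, and comparing leading monomials shows that it is a power of $q$.

Suppose that $d=2$, so that $G_1$ is elliptic. The Galois involution $\iota$ of $H/E_\ell$ preserves $\Lambda$. Hence it preserves the unit group $F^\times u^{\mathbb Z}$ and the subfield $F$. It exchanges $U=0$ and $U=\infty$, so $\iota(u)\in Fu^{-1}$. Thus $\iota$ acts on $D$, fixes $E$, and induces an automorphism of the curve $G_1$ that conjugates $\sigma_1$ to $\sigma_1^{-1}$. As $\tau_1$ has infinite order, this automorphism is $g\mapsto-g$ for a suitable origin.

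The simple modules $\cN$ and $\iota(\cN)$ are stable under $u$. They intersect because $D$ has rank one, so they are equal. Composing $\iota$ with a scalar, we get an $E$-linear automorphism $\iota_1$ of $X_1$ which normalizes $K_1$ and acts on it by $g\mapsto-g$.

The squares of $\iota_1$ and $\iota_1u_1$ lie in $\End X_1=K_1$. By Tsen's theorem, each is a norm for the corresponding involution of $K_1$. So we can rescale $\iota_1$ and then $u_1$ to achieve $\iota_1^2=(\iota_1u_1)^2=1$.

Now $X_1$ is a module over the skew group ring of $Q_1$ for the involution defining $\Sk(G_1,\tau_1)$. This ring is $M_2(\Sk(G_1,\tau_1))$, and $X_1$ is its simple module. So the commutant is isomorphic to $\Sk(G_1,\tau_1)$, and $X_1$ has dimension $2$ over it. The commutant contains $E$, and $\dim_EX_1=2$. Therefore $E\simeq\Sk(G_1,\tau_1)$.
\qed

\subsection{Proof of Corollary \ref{cor;main}}

Bell's theorem \cite[Theorem 1.4]{Bell} states the following. Let $A$ be a finitely generated domain of Gelfand--Kirillov dimension less than $3$ over an algebraically closed field. Then $\Frac A$ has finite left dimension over each noncommutative division subalgebra. This applies to the quantum plane. It also applies to the degree zero part of the localization of a Sklyanin algebra at its central cubic element. So Theorem \ref{thm;main} applies to $E$.

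Suppose that $E\subset\Sk(G,\tau)$. Then $Z'$ lies in the function field of the rational surface $(G'\times\Gm)/\pm1$. Hence $C_0$ is rational. Since $C$ is elliptic, we have $d=2$, and $E$ is a Sklyanin skew field.

Finally, the fixed skew field of a finite group has finite index, so it is noncommutative.
\qed

\end{document}
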